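# Stability of the Hopf fibration and the conformal energy of maps with large Hopf invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the excess conformal energy of a homotopically nontrivial map $\mathbb S^3\to\mathbb S^2$ is comparable to its distance from the family of Hopf fibrations. We prove a similar two-sided bound for the sharp helicity inequality in every dimension $n\equiv3\pmod 4$. We also find the leading asymptotics of the least conformal energy as the Hopf invariant tends to infinity. The constant is given by a planar problem, and the macroscopic field of almost minimizers is, up to Möbius transformations, the Hopf field.

## 1. Introduction and main results

Maps from three-dimensional space to the two-sphere describe knotted solitons in several field theories. The basic question about them is how much energy a given amount of linking requires, and which configurations come close to this amount. We study this question for the conformally invariant energy
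$$
E(u):=\int_{\mathbb S^3}|du|^3,\qquad u\in W^{1,3}(\mathbb S^3,\mathbb S^2),
$$
which appears in the physics literature in [Ni]. Let $\omega$ be the area form of the unit sphere $\mathbb S^2$. The Hopf invariant of $u$ is the integer
$$
Q(u):=\frac1{16\pi^2}\int_{\mathbb S^3}\alpha\wedge d\alpha,\qquad d\alpha=u^*\omega ,
$$
and we set $E_Q:=\inf\{E(u):Q(u)=Q\}$. In terms of unit quaternions, the Hopf fibration is $h(x)=x\mathbf k\bar x$. We orient $\mathbb S^3$ so that $Q(h)=1$. One has $|dh|^2=8$ and $|h^*\omega|=4$.

Rivière [Ri] showed that $E_Q$ grows like $|Q|^{3/4}$ and that $h$ is a local minimizer. (For the same growth law in the Faddeev model, see [VK, LY].) Global minimality was proved recently by Wang and Zhang [WZ2]. Their sharp helicity inequality, recalled below, gives the second step in
$$
E(u)\ \ge\ 2\sqrt2\int_{\mathbb S^3}|u^*\omega|^{3/2}\ \ge\ 2\sqrt2\cdot16\pi^2\,|Q(u)|^{3/4}=E(h)\,|Q(u)|^{3/4}. \tag{1.1}
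$$

This leaves two problems which, to our knowledge, are open. Does the excess $E(u)-E(h)$ control the distance to the minimizers, without any closeness assumption? And what are the true size of $E_Q$ and the shape of almost minimizers when $Q$ is large?

For the first problem, let
$$
\mathsf d(u):=\inf_{v=h\circ\Phi}\int_{\mathbb S^3}\big(|dv|\,|du-dv|^2+|du-dv|^3\big),
$$
where $\Phi$ runs through the Möbius transformations of $\mathbb S^3$ of either orientation.

**Theorem 1.1.** *There is a constant $C$ such that every $u\in W^{1,3}(\mathbb S^3,\mathbb S^2)$ with $Q(u)\ne0$ satisfies*
$$
C^{-1}\,\mathsf d(u)\le E(u)-E(h)\le C\,\mathsf d(u).
$$

The answer to the second problem involves the planar constant
$$
\gamma:=\inf_\psi\frac{\int_\square|\nabla\psi|^3}{\big|\int_\square\psi^*\omega\big|^{3/2}}. \tag{1.2}
$$
Here $\square=[-\frac12,\frac12]^2$, and $\psi\in W^{1,3}(\square,\mathbb S^2)$ is constant on $\partial\square$ and has nonzero degree. For a closed two-form $F\in L^{3/2}$ we use the conformally invariant norm
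$$
\|F\|_*:=\inf\{\|\alpha\|_3:\ d\alpha=F\}.
$$

**Theorem 1.2.** *One has $\gamma>2\sqrt2$ and*
$$
\lim_{|Q|\to\infty}\frac{E_Q}{|Q|^{3/4}}=16\pi^2\gamma,\qquad\qquad \inf_{|Q|\ge2}\frac{E_Q}{|Q|^{3/4}}>E(h).
$$
*Moreover, there is a constant $C$ with the following property. If $0\le\delta\le1$, $Q_k:=Q(u_k)\to+\infty$ and $\limsup_k E(u_k)/E_{Q_k}\le1+\delta$, then*
$$
\limsup_{k\to\infty}\ \inf_\Phi\big\|Q_k^{-1/2}u_k^*\omega-(h\circ\Phi)^*\omega\big\|_*^2\le C\delta . \tag{1.3}
$$

Thus (1.1) is not asymptotically sharp. Nevertheless, by the case $\delta=0$, the fibers of almost minimizers follow on average those of a single Hopf fibration.

Both theorems rest on an analysis of the helicity inequality, which we carry out in all dimensions $n=2m-1$ with $m\ge2$ even. Let $p=n/m\in(1,2)$, and let $\mathcal Z$ be the space of closed $m$-forms of class $L^p$ on $\mathbb S^n$. The helicity of $F=d\alpha\in\mathcal Z$ is $\mathcal H(F):=\int\alpha\wedge F$. An $(m-1)$-form $\xi$ with $*d\xi=m\xi$ is called a positive Killing form. Let $\mathcal M$ be the cone of all $\Phi^*d\xi$, where $\xi$ is such a form and $\Phi$ is an orientation-preserving Möbius transformation. The theorem of Wang and Zhang [WZ2, Theorem 1.1] states that
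$$
\mathcal D(F):=\|F\|_p^2-S_n\mathcal H(F)\ge0\quad\text{for }F\in\mathcal Z,\qquad S_n:=m|\mathbb S^n|^{1/n}, \tag{1.4}
$$
with equality if and only if $F\in\mathcal M$. For $n=3$ one has $S_3=(16\pi^2)^{1/3}$, and $\mathcal M$ consists of the nonnegative multiples of the forms $(h\circ\Phi)^*\omega$.

**Theorem 1.3.** *There is a constant $C_n$ such that every $F\in\mathcal Z$ satisfies*
$$
C_n^{-1}\,\mathcal I(F)\le\mathcal D(F)\le C_n\,\mathcal I(F),\qquad 
\mathcal I(F):=\|F\|_p^{2-p}\inf_{G\in\mathcal M}\int_{\mathbb S^n}\frac{|F-G|^2}{(|F|+|G|)^{2-p}} .
$$
*In particular, $\inf_{G\in\mathcal M}\|F-G\|_p^2\lesssim\mathcal D(F)$.*

Let us place these results in context. For the scalar Sobolev inequality the stability question was asked by Brezis and Lieb [BL] and answered by Bianchi and Egnell [BE]. We follow their scheme of combining compactness with a spectral gap. For non-quadratic norms, small and large values of the perturbation have to be treated differently, as in the work of Figalli and Zhang [FZ]. The counterpart of Theorem 1.1 for degree one maps $\mathbb S^n\to\mathbb S^n$ is due to Bernand-Mantel, Muratov and Simon [BMS] for $n=2$ and to Guerra, Lamy and Zemas [GLZ] in general. Second variations at $h$ and curl-Sobolev quotients at Killing forms have been studied before [Ur, Ri, WZ1]. We claim no novelty for the linear Lemmas 4.1 and 5.2, but include their short proofs. Note that $u^*\omega$ does not change if $u$ is composed with an area-preserving map of $\mathbb S^2$, so Theorem 1.3 alone does not control $u$.

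The difficulty in Theorem 1.2 is that the helicity is nonlocal, while $u_k$ may oscillate and concentrate on an unbounded number of scales. We show that $u_k^*\omega$ can be replaced by a closed form with almost the same helicity, for which the first inequality in (1.1) holds with $\gamma$ in place of $2\sqrt2$. To construct it we iterate an improved Sobolev inequality of Frank and Loss [FL], in the manner of the profile decompositions in [So, Ge].

The constants $C$ and $C_n$ come from compactness and are not explicit, and we do not compute the numerical value of $\gamma$.

## 2. Preliminaries

This section lists the known facts that we use besides (1.4).

*Primitives.* The exponent $q=n/(m-1)$ is both the dual exponent and the Sobolev exponent of $p$. By $L^p$ Hodge theory [ISS], every $F\in\mathcal Z$ has a unique coexact primitive $\alpha$, and $\|\alpha\|_q\lesssim\|\alpha\|_{W^{1,p}}\lesssim\|F\|_p$. The pairing $\int\alpha\wedge G$ of $F=d\alpha$ and $G\in\mathcal Z$ is symmetric and does not depend on the choice of $\alpha\in L^q$. In particular, for $n=3$,
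$$
\|F\|_*\lesssim\|F\|_{3/2},\qquad|\mathcal H(F)-\mathcal H(G)|\le\|F-G\|_*\,\|F+G\|_{3/2}. \tag{2.1}
$$
The quantities $\|F\|_p$, $\mathcal H(F)$ and $\mathcal I(F)$ are invariant under orientation-preserving Möbius transformations.

*The curl operator.* On coexact $(m-1)$-forms, $\operatorname{curl}=*d$ is self-adjoint with eigenvalues $\pm m,\pm(m+1),\dots$; see [Bä]. We denote the eigenspaces by $V_\lambda$. Let $K$ be the inverse of curl, extended by zero to exact forms. It is compact on $L^2$ and bounded from $L^p$ to $L^q$, and $\mathcal H(*B)=\int B\cdot KB$ for coexact $B$. Every $\xi\in V_m$ has constant length and satisfies
$$
\nabla_X\xi=\iota_X{*\xi}=-*(X^\flat\wedge\xi); \tag{2.2}
$$
see, for instance, [Zh, Section 2]. Since $\xi$ has odd degree, $\xi\wedge\xi=0$. Hence, for any function $f$,
$$
\xi\cdot\operatorname{curl}(f\xi)=mf|\xi|^2. \tag{2.3}
$$

*Sobolev maps.* Smooth maps are dense in $W^{1,3}(\mathbb S^3,\mathbb S^2)$ [SU]. Therefore $u^*\omega\in\mathcal Z$, and $Q$ is continuous and integer valued. Smooth maps that are constant near a point are dense as well. By Möbius transformations two such maps can be made constant on opposite hemispheres, and after a rotation of the target they can be glued. Thus
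$$
E_{Q+Q'}\le E_Q+E_{Q'}. \tag{2.4}
$$
A reflection shows that $E_{-Q}=E_Q$.

*An improved Sobolev inequality.* For $n=3$, stereographic projection identifies $\mathcal Z$ with the closed two-forms in $L^{3/2}(\mathbb R^3)$, because a point has zero $3$-capacity. It preserves $\|\cdot\|_{3/2}$, $\|\cdot\|_*$ and $E$. On $\mathbb R^3$ every such form satisfies [FL, Proposition 6.1]
$$
\|F\|_*^2\lesssim\|F\|_{3/2}\ \sup_{s>0}\,s\,\|e^{s\Delta}F\|_\infty . \tag{2.5}
$$

## 3. Compactness of optimizing sequences

We first prove a qualitative form of Theorem 1.3.

**Proposition 3.1.** *Let $F_k\in\mathcal Z$ satisfy $\|F_k\|_p=1$ and $\mathcal D(F_k)\to0$. Then there are orientation-preserving Möbius transformations $\Phi_k$ and a $\xi\in V_m$ such that, along a subsequence, $\Phi_k^*F_k\to*\xi$ in $L^p$.*

*Proof.* By Hersch's centering lemma [He] we may assume that $\int x\,|F_k|^p=0$. Let $\alpha_k$ be the coexact primitive of $F_k$. Along a subsequence, $\alpha_k\to\alpha$ weakly in $W^{1,p}$ and strongly in $L^p$. Put $F=d\alpha$ and $\beta_k=\alpha_k-\alpha$. We may also assume that, as measures,
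$$
|F_k|^p\rightharpoonup\mu,\qquad|\beta_k|^q\rightharpoonup\tilde\nu,\qquad\beta_k\wedge d\beta_k\rightharpoonup\nu .
$$
By Lions' lemma [Li, Lemma I.1], applied to $|\beta_k|$, the measure $\tilde\nu$ is purely atomic. Hölder's inequality gives $|\int\varphi\,d\nu|\lesssim\|\varphi\|_{L^q(\tilde\nu)}$ for continuous $\varphi$. Hence $\nu=\sum_j\nu_j\delta_{x_j}$ is purely atomic too. Let $\mu_j=\mu(\{x_j\})$ and $a=\|F\|_p^p$. By weak lower semicontinuity, $a+\sum_j\mu_j\le1$.

Let $\chi$ be a smooth cut-off function. Since $\beta_k\wedge\beta_k=0$, we have
$$
\mathcal H(d(\chi\beta_k))=\int\chi^2\beta_k\wedge d\beta_k,\qquad\|d(\chi\beta_k)\|_p\le\|\chi F_k\|_p+\|\chi F\|_p+o(1).
$$
We apply (1.4) to $d(\chi\beta_k)$, let $k\to\infty$, and then shrink the support of $\chi$ to $x_j$. This gives $S_n\nu_j\le\mu_j^{2/p}$. By weak convergence, $\mathcal H(F_k)=\mathcal H(F)+\mathcal H(d\beta_k)+o(1)$. Consequently,
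$$
1=S_n\mathcal H(F)+S_n\sum_j\nu_j\le a^{2/p}+\sum_j\mu_j^{2/p}.
$$
Since $2/p>1$, one of the numbers $a,\mu_j$ equals one. The probability measure $\mu$ has barycenter zero, so it is not a point mass. Thus $a=1$, and $F_k\to F$ in $L^p$ by uniform convexity. The limit satisfies $\mathcal D(F)=0$ and so belongs to $\mathcal M$. One more Möbius transformation brings it into the form $*\xi$. ∎

## 4. Stability of the helicity inequality

In this section only, we normalize the measure on $\mathbb S^n$ to have mass one. Writing $F=*B$ and omitting the common factor $|\mathbb S^n|^{2/p}$ from $\mathcal D$ and $\mathcal I$, we have
$$
\mathcal D=\|B\|_p^2-m(B,KB).
$$
We denote by $\mathcal Y_l$ the space of spherical harmonics of degree $l$.

### 4.1. A spectral gap

**Lemma 4.1.** *Let $\xi\in V_m$ with $|\xi|=1$. There is a $c_0\in(0,\frac12]$ such that every coexact $b\in L^2$ that is orthogonal to $V_m$ and to $x_1\xi,\dots,x_{n+1}\xi$ satisfies*
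$$
\|b\|_2^2-\tfrac1m\|\xi\cdot b\|_2^2-m(b,Kb)\ge c_0\|b\|_2^2 . \tag{4.1}
$$

*Proof.* Let $\zeta\in V_\lambda$. The Weitzenböck formula gives $\nabla^*\nabla\zeta=(\lambda^2-m(m-1))\zeta$, and (2.2) gives $\nabla\xi\cdot\nabla\zeta=*\xi\cdot d\zeta=\lambda\,\xi\cdot\zeta$. Therefore
$$
-\Delta(\xi\cdot\zeta)=(\lambda-m)(\lambda+m-2)\,\xi\cdot\zeta .
$$
This means that $\xi\cdot\zeta\in\mathcal Y_l$ if $\lambda=m+l$, and $\xi\cdot\zeta\in\mathcal Y_{l+2}$ if $\lambda=-(m+l)$.

Write $b=b_1+b_2+b_3$, where $b_1\in V_{m+1}$, $b_2\in V_{m+2}$ and $b_3$ collects the remaining eigenspaces. By the above, $\xi\cdot b_1$ is the component of $\xi\cdot b$ in $\mathcal Y_1$, so it vanishes by assumption. Let $\zeta^\perp=\zeta-(\xi\cdot\zeta)\xi$. Since $1-\frac1m\ge\frac m{m+2}$, the left side of (4.1) is at least
$$
\frac1{m+1}\|b_1\|_2^2+\frac1m\|b_2^\perp+b_3^\perp\|_2^2+\Big(\frac m{m+2}-\frac m{m+3}\Big)\|b_3\|_2^2 .
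$$
This controls $\|b_1\|_2^2+\|b_2^\perp\|_2^2+\|b_3\|_2^2$. Finally, if $f\xi\in V_{m+2}$, then (2.3) gives $(m+2)f=mf$, so $f=0$. Thus $b_2\mapsto b_2^\perp$ is injective on the finite-dimensional space $V_{m+2}$, and (4.1) follows. ∎

The orthogonality conditions can be arranged by a Möbius transformation. Let $\Pi$ be the orthogonal projection onto $V_m$. For $a\in\mathbb R^{n+1}$ let $\Phi_a$ be the time-one flow of the conformal field $\nabla(a\cdot x)$, and put $B_a=*\Phi_a^*(*B)$.

**Lemma 4.2.** *Let $\xi\in V_m$ with $|\xi|=1$, and let $B_k\to\xi$ in $L^p$. Then there are $a_k\to0$ such that, for large $k$, the form $(B_k)_{a_k}$ is orthogonal to $x_i\,\Pi(B_k)_{a_k}$ for all $i$.*

*Proof.* The functions $G_i(a,B)=(B_a,x_i\Pi B_a)$ are of class $C^1$ on $\mathbb R^{n+1}\times L^p$, since a change of variables moves $\Phi_a$ onto smooth forms. They vanish at $(0,\xi)$. With $\ell=a\cdot x$, the Hessian of $\ell$ is $-\ell$ times the metric, so (2.2) gives
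$$
\tfrac d{dt}\big|_{t=0}\,\xi_{ta}=\nabla_{\nabla\ell}\,\xi-m\ell\xi=-\operatorname{curl}(\ell\xi).
$$
This form is orthogonal to $V_m$, because $\xi\cdot\zeta$ is constant for $\zeta\in V_m$. By (2.3), the derivative of $G_i$ at $(0,\xi)$ in the direction $a$ is therefore $-m\int\ell x_i=-ma_i/(n+1)$. The implicit function theorem applies. ∎

### 4.2. Proof of Theorem 1.3

For $|\xi|=1$ let $R_\xi(b)=|\xi+b|^p-1-p\,\xi\cdot b$. By strict convexity and Taylor's formula,
$$
R_\xi(b)\asymp\min\{|b|^2,|b|^p\}\asymp\frac{|b|^2}{(|\xi+b|+1)^{2-p}} \tag{4.2}
$$
and, for $|b|\le\frac12$,
$$
\tfrac2pR_\xi(b)\ge|b|^2-\tfrac1m(\xi\cdot b)^2-C_1|b|^3 . \tag{4.3}
$$

*The lower bound.* Suppose that $\|F_k\|_p=1$, $\mathcal I(F_k)>0$ and $\mathcal D(F_k)/\mathcal I(F_k)\to0$. The choice $G=0$ shows that $\mathcal I(F_k)\le1$, so $\mathcal D(F_k)\to0$. We apply Proposition 3.1 and Lemma 4.2, and multiply by constants tending to one. We may then assume that $*F_k=\xi_k+b_k$, where
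$$
\xi_k\in V_m,\quad|\xi_k|=1,\quad\xi_k\to\xi,\quad\|b_k\|_p\to0,\quad b_k\perp V_m,\quad b_k\perp x_i\xi_k .
$$
Since $2/p>1$,
$$
\mathcal D(F_k)=\Big(1+\int R_{\xi_k}(b_k)\Big)^{2/p}-1-m(b_k,Kb_k)\ge\frac2p\int R_{\xi_k}(b_k)-m(b_k,Kb_k). \tag{4.4}
$$

Fix $\eta\in(0,\frac12]$ with $C_1\eta\le c_0/2$. Let $b_k'=b_k\mathbf 1_{\{|b_k|\le\eta\}}$, $b_k''=b_k-b_k'$ and
$$
\delta_k^2:=\|b_k'\|_2^2+\|b_k''\|_p^p .
$$
Then $\delta_k\to0$, and $\mathcal I(F_k)\lesssim\delta_k^2$ by (4.2). Because $p<2$, we have $\|b_k''\|_p\le\delta_k^{2/p}=o(\delta_k)$.

Along a subsequence, $b_k'/\delta_k\rightharpoonup w$ in $L^2$ and $\|b_k'\|_2^2/\delta_k^2\to\sigma\in[0,1]$. It follows that $b_k/\delta_k\rightharpoonup w$ in $L^p$, so $w$ satisfies the hypotheses of Lemma 4.1. Since $K$ is compact on $L^2$ and bounded from $L^p$ to $L^q$,
$$
\delta_k^{-2}(b_k,Kb_k)\to(w,Kw).
$$
The quadratic form $A(b)=\|b\|_2^2-\frac1m\|\xi\cdot b\|_2^2$ is at least $\frac12\|b\|_2^2$. Hence
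$$
\liminf_k A(b_k'/\delta_k)\ge A(w)+\tfrac12(\sigma-\|w\|_2^2).
$$
In (4.4) we use (4.3) where $|b_k|\le\eta$ and (4.2) elsewhere. With a constant $c_\eta>0$, and by Lemma 4.1, we obtain
$$
\begin{aligned}
\liminf_k\frac{\mathcal D(F_k)}{\delta_k^2}&\ge A(w)-m(w,Kw)+\tfrac12(\sigma-\|w\|_2^2)-C_1\eta\sigma+c_\eta(1-\sigma)\\
&\ge\tfrac12c_0\sigma+c_\eta(1-\sigma)>0 .
\end{aligned}
$$
This is a contradiction.

*The remaining assertions.* Let $\|F\|_p=1$. Let $G\in\mathcal M$ be such that the integral $I$ in the definition of $\mathcal I(F)$ is at most $1$; only such $G$ matter for the infimum. By Hölder's inequality,
$$
\|F-G\|_p^2\le I\,(1+\|G\|_p)^{2-p}.
$$
This implies first that $\|G\|_p\lesssim1$ and then that $\|F-G\|_p^2\lesssim I$, which gives the last assertion of the theorem.

It remains to show that $\mathcal D(F)\lesssim I$. Since $\mathcal D(F)\lesssim1$, we may assume that $I$ is small, so that $\|G\|_p$ is close to one. After a Möbius transformation and a rescaling, $G=*\xi$ with $|\xi|=1$, and $*F=\xi+b$. With $\tau=\int\xi\cdot b$ we find
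$$
\mathcal D(F)=\Big(1+p\tau+\int R_\xi(b)\Big)^{2/p}-1-2\tau-m(b,Kb)\lesssim\int R_\xi(b)+\|b\|_p^2\lesssim I .\qquad∎
$$

## 5. Stability of the Hopf fibration

From now on $n=3$, and the measure is the standard one.

### 5.1. Compactness

The next lemma is stated for all $Q$, since it is also needed for Theorem 1.2.

**Lemma 5.1.** *Let $Q\ge1$, $Q(u_k)=Q$ and $E(u_k)\to E(h)Q^{3/4}$. Then $Q=1$, and there are Möbius transformations $\Phi_k$ such that, along a subsequence, $u_k\circ\Phi_k\to h$ in $W^{1,3}$.*

*Proof.* By (1.1), $\mathcal D(u_k^*\omega)\to0$. By Proposition 3.1 we may assume that $u_k^*\omega\to\sqrt Q\,h^*\omega$ in $L^{3/2}$. We may also assume that $u_k\to u$ weakly in $W^{1,3}$ and strongly in $L^3$. The $2\times2$ minors of $du_k$ converge weakly in $L^{3/2}$ to those of $du$, and so $u^*\omega=\sqrt Q\,h^*\omega$. Thus
$$
|du|^2\ge2|u^*\omega|=8\sqrt Q\quad\text{a.e.},
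$$
which gives $E(u)\ge\lim_kE(u_k)$. Hence the convergence is strong in $W^{1,3}$, and equality holds almost everywhere.

It follows that $du$ has two singular values equal to $2Q^{1/4}$ and that its kernel is tangent to the fibers of $h$. Therefore $u=\psi\circ h$, where $\psi:\mathbb S^2\to\mathbb S^2$ is Lipschitz and $Q^{-1/4}d\psi$ is almost everywhere an orientation-preserving isometry. By Weyl's lemma $\psi$ is holomorphic, hence smooth. Comparing Gauss curvatures gives $Q=1$, so $\psi$ is a rotation. Then $\psi(h(x))=h(ax)$ for some unit quaternion $a$, and the lemma follows. ∎

### 5.2. The second variation

Let $R(P)=|dh+P|^3-|dh|^3-3|dh|\,dh\cdot P$. Since $|dh|^2=8$,
$$
R(P)\asymp|P|^2+|P|^3,\qquad R(P)=3\sqrt2\,\big(|P|^2+\tfrac18(dh\cdot P)^2\big)+O(|P|^3). \tag{5.1}
$$
If $u=h+v$ takes values in $\mathbb S^2$, then $h\cdot v=-\frac12|v|^2$. Together with $-\Delta h=8h$, this gives
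$$
E(u)-E(h)=\int R(dv)-24\sqrt2\int|v|^2 . \tag{5.2}
$$
The second variation is therefore a multiple of
$$
J(w):=\int\Big(|dw|^2+\tfrac18(dh\cdot dw)^2-8|w|^2\Big),\qquad w\in W^{1,2}(\mathbb S^3,\mathbb R^3),\quad w\cdot h=0 .
$$
Let $\mathcal K$ be the space of all $dh(Y)$ with $Y$ a conformal Killing field on $\mathbb S^3$.

**Lemma 5.2.** *One has $J(w)\ge0$, with equality if and only if $w\in\mathcal K$.*

*Proof.* Let $(\mathbf i_1,\mathbf i_2,\mathbf i_3)=(\mathbf i,\mathbf j,\mathbf k)$, $X_a(x)=x\mathbf i_a$ and $e_a(x)=x\mathbf i_a\bar x$. Then $h=e_3$, $[X_a,X_b]=2\epsilon_{abc}X_c$ and $X_ae_b=2\epsilon_{abc}e_c$. Write $w=f_1e_1+f_2e_2$, $f=f_1+if_2$ and $Z=X_1-iX_2$. We compute
$$
|dw|^2=|X_1f|^2+|X_2f|^2+|(X_3+2i)f|^2+4|f|^2,\qquad dh\cdot dw=-2\operatorname{Im}Zf .
$$

The complexification of $\mathcal Y_l$ is the orthogonal sum of spaces $\mathcal Y_{l,j}$, $j=-l,-l+2,\dots,l$, of complex dimension $l+1$, on which $X_3=ij$. By the commutation relations, $Z$ maps $\mathcal Y_{l,j}$ to $\mathcal Y_{l,j+2}$, and $Z^*Z=l(l+2)-j(j+2)$ on $\mathcal Y_{l,j}$. Denoting the components of $f$ by $f_{l,j}$, we obtain
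$$
J(w)=\sum_{l\ge0}\Big[\sum_j\big(l(l+2)+4j\big)\|f_{l,j}\|_2^2+\tfrac12\Big\|\operatorname{Im}\sum_jZf_{l,j}\Big\|_2^2\Big].
$$
We examine the brackets and count the real dimensions of their null spaces.

- For $l=0$ the bracket vanishes. This gives dimension $2$.
- For $l=1$ we have $Zf_{1,1}=0$. The function $g=Zf_{1,-1}\in\mathcal Y_{1,1}$ satisfies $\int g^2=0$, so $\|\operatorname{Im}g\|_2^2=\frac12\|g\|_2^2=2\|f_{1,-1}\|_2^2$. The bracket equals $7\|f_{1,1}\|_2^2$. This gives dimension $4$.
- For $l=2$ the bracket is nonnegative. It vanishes only if $f_{2,0}=f_{2,2}=0$ and $Zf_{2,-2}\in\mathcal Y_{2,0}$ is real valued. As $Z$ is injective on $\mathcal Y_{2,-2}$, this gives dimension at most $3$.
- For $l\ge3$ the bracket is positive definite.

Thus $J\ge0$, and its null space has dimension at most $9$. It contains $\mathcal K$, as one sees by applying (5.1) and (5.2) to $u=h\circ e^{tY}$. The conformal Killing fields form a space of dimension $10$, and a vertical field $\varphi X_3$ is conformal only if $\varphi$ is constant. Hence $\dim\mathcal K=9$. ∎

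### 5.3. Proof of Theorem 1.1

The upper bound follows from (5.1), (5.2) and Möbius invariance.

For the lower bound, suppose that $Q(u_k)\ne0$, $\mathsf d(u_k)>0$ and $E(u_k)-E(h)=o(\mathsf d(u_k))$. Since $\mathsf d(u_k)\lesssim E(u_k)+E(h)$, we have $E(u_k)\to E(h)$. By (1.1), and after a reflection if necessary, $Q(u_k)=1$ for large $k$. By Lemma 5.1 we may assume that $v_k:=u_k-h\to0$ in $W^{1,3}$.

We may also assume that $v_k\perp\mathcal K$ in $L^2$. Indeed, let $Y$ range over a complement of $\mathbb RX_3$ among the conformal Killing fields. The projection of $u\circ e^Y-h$ onto $\mathcal K$ is a $C^1$ function of $Y$ and $u\in L^2$. Its derivative in $Y$ at $(0,h)$ is the isomorphism $Y\mapsto dh(Y)$, so the implicit function theorem applies.

Put $\delta_k^2=\int R(dv_k)$. Then $\delta_k\to0$ and $\mathsf d(u_k)\lesssim\delta_k^2$, so (5.2) implies
$$
24\sqrt2\,\delta_k^{-2}\|v_k\|_2^2\to1 .
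$$
By this and (5.1), a subsequence of $v_k/\delta_k$ converges, weakly in $W^{1,2}$ and strongly in $L^2$, to some $w\perp\mathcal K$ with $24\sqrt2\,\|w\|_2^2=1$. From $h\cdot v_k=-\frac12|v_k|^2$ we get $h\cdot w=0$.

The complement of $\Omega_k=\{|dv_k|^2\le\delta_k\}$ has measure $O(\delta_k)$, so $\mathbf 1_{\Omega_k}dv_k/\delta_k\rightharpoonup dw$ in $L^2$. The expansion in (5.1) and lower semicontinuity give
$$
1\ge\liminf_k\delta_k^{-2}\int_{\Omega_k}R(dv_k)\ge3\sqrt2\int\Big(|dw|^2+\tfrac18(dh\cdot dw)^2\Big)=3\sqrt2\,J(w)+1 .
$$
By Lemma 5.2, $w\in\mathcal K$. Hence $w=0$, a contradiction. ∎

## 6. The planar problem

We need two facts about the constant in (1.2). The first reflects the curvature of the target.

**Lemma 6.1.** $\gamma>2\sqrt2$.

*Proof.* Let $J_\psi=*\psi^*\omega$ and
$$
W_\psi:=2^{-3/2}|\nabla\psi|^3-\tfrac32J_\psi+\tfrac12 .
$$
With $t=\frac12|\nabla\psi|^2\ge J_\psi$ we have $W_\psi\ge t^{3/2}-\frac32t+\frac12\ge0$. Moreover, $W_\psi=0$ only where $\nabla\psi$ is an orientation-preserving isometry.

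Consider a competitor in (1.2), of degree $d\ge1$ without loss of generality. Rescale it to a square of side $\sqrt{4\pi d}>1$. Then $J_\psi$ has mean one, and the quotient in (1.2) equals $2\sqrt2\,(1+\overline W)$, where $\overline W$ is the mean of $W_\psi$. Thus $\gamma\ge2\sqrt2$. Some unit subsquare satisfies $\int W_\psi\le4\overline W$.

If $\gamma=2\sqrt2$, we therefore obtain maps $\psi_k:\square\to\mathbb S^2$ with $\int_\square W_{\psi_k}\to0$. They are bounded in $W^{1,3}$. Along a subsequence, $\psi_k\to\psi$ weakly and uniformly, and $J_{\psi_k}\rightharpoonup J_\psi$ in $L^{3/2}$. By lower semicontinuity $W_\psi=0$ almost everywhere. Then $\psi$ is holomorphic, and hence a smooth local isometry from the plane to $\mathbb S^2$. This is impossible. ∎

The second fact is that the boundary condition in (1.2) does not matter when the energy is large.

**Lemma 6.2.** *For every $\varepsilon>0$ there is a $C_\varepsilon$ such that every smooth $\psi:\square\to\mathbb S^2$ satisfies*
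$$
\Big|\int_\square\psi^*\omega\Big|^{3/2}\le(\gamma^{-1}+\varepsilon)\int_\square|\nabla\psi|^3+C_\varepsilon .
$$

The proof uses the averaged projections of Hardt and Lin [HL]. For the target $\mathbb S^2$ they require an exponent below $3$, so we first lift the boundary values to $\mathbb S^3$.

*Proof.* Let $e=\int_\square|\nabla\psi|^3$ and $0<\tau<\frac14$. Choose $s\in(1-2\tau,1-\tau)$ such that $\Gamma=\partial(s\square)$ satisfies $\int_\Gamma|\nabla\psi|^3\lesssim e/\tau$. Lift the loop $\psi|_\Gamma$ horizontally through $h$, and close it up by a uniform rotation along the fibers through a total angle of at most $2\pi$. This gives a Lipschitz loop $\hat\psi:\Gamma\to\mathbb S^3$ with $h\circ\hat\psi=\psi$ and $|\hat\psi'|\lesssim|\nabla\psi|+1$.

On the collar $A=(s+\tau^2)\square\setminus s\square$, interpolate linearly along rays between $\hat\psi$ and a fixed point of $\mathbb S^3$. The resulting Lipschitz map $V$ takes values in the closed unit ball of $\mathbb R^4$, and
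$$
\int_A|\nabla V|^3\lesssim\tau e+\tau^{-4}.
$$
For $|a|<\frac12$ let $\pi_a$ be the projection of this ball onto $\mathbb S^3$ along rays from $a$. It fixes $\mathbb S^3$, and $|D\pi_a(y)|\lesssim|y-a|^{-1}$. The set $V(\overline A)$ is compact and has measure zero, and $|y|^{-3}$ is locally integrable in $\mathbb R^4$. Averaging over $a$, we find an $a\notin V(\overline A)$ with
$$
\int_A|\nabla(\pi_a\circ V)|^3\lesssim\int_A|\nabla V|^3 .
$$

Define $\tilde\psi$ to be $\psi$ on $s\square$, $h\circ\pi_a\circ V$ on $A$, and constant on the rest of $\square$. It is Lipschitz, and its energy is $\tilde e\le(1+C\tau)e+C\tau^{-4}$. It differs from $\psi$ on a set of measure $O(\tau)$. Hence, by (1.2) and Hölder's inequality,
$$
\Big|\int_\square\psi^*\omega\Big|\le(\tilde e/\gamma)^{2/3}+C\tau^{1/3}(e+\tilde e)^{2/3}.
$$
The lemma follows by choosing $\tau$ small in terms of $\varepsilon$. ∎

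## 7. Removing the oscillations

The lower bound in Theorem 1.2 will follow from the next proposition.

**Proposition 7.1.** *Let $u_k:\mathbb S^3\to\mathbb S^2$ be smooth, let $t_k\to\infty$ and suppose that $t_k^{-3}E(u_k)\to\Lambda\in(0,\infty)$. Put $F_k=t_k^{-2}u_k^*\omega$. Then, along a subsequence, there are $G_k\in\mathcal Z$ with*
$$
\|F_k-G_k\|_*\to0\qquad\text{and}\qquad\limsup_k\|G_k\|_{3/2}^{3/2}\le\Lambda/\gamma .
$$

We work on $\mathbb R^3$ throughout this section, and begin with the estimate at a single scale.

**Lemma 7.2.** *If, in this situation, $F_k\rightharpoonup F$ in $L^{3/2}$, then every open set $U\subset\mathbb R^3$ satisfies*
$$
\gamma\int_U|F|^{3/2}\le\liminf_kt_k^{-3}\int_U|\nabla u_k|^3 .
$$

*Proof.* We pass to a subsequence that realizes the lower limit and along which $t_k^{-3}|\nabla u_k|^3dx$ converges vaguely to a measure $\mu$. Let $\nu$ be a unit vector, and let $D$ be a closed cube of side $r$ with an edge parallel to $\nu$. We apply Lemma 6.2, rescaled, on the slices of $D$ orthogonal to $\nu$. By Jensen's inequality,
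$$
\Big|\frac1{|D|}\int_D*F_k\cdot\nu\Big|^{3/2}\le\frac{\gamma^{-1}+\varepsilon}{|D|}\int_Dt_k^{-3}|\nabla u_k|^3+\frac{C_\varepsilon}{r^3t_k^3}.
$$
Letting $k\to\infty$ and then $\varepsilon\to0$, we obtain
$$
\gamma\,\Big|\frac1{|D|}\int_D*F\cdot\nu\Big|^{3/2}\le\frac{\mu(D)}{|D|}.
$$
Lebesgue's differentiation theorem, applied for a countable dense set of directions $\nu$, gives $\mu\ge\gamma|F|^{3/2}dx$. Since $U$ is open, the lower limit in the statement is at least $\mu(U)$. ∎

*Proof of Proposition 7.1.* We pass to subsequences without further mention. By a *frame* we mean a sequence of maps $g_k(x)=\lambda_kx+a_k$ with $\lambda_k>0$. Its *profile* is the weak limit of $g_k^*F_k$ in $L^{3/2}$, which is a closed form. Two frames $(g_k)$ and $(g_k')$ are *independent* if $g_k^{-1}g_k'$ leaves every compact subset of the group of such maps. In that case $(g_k^{-1}g_k')^*G\rightharpoonup0$ for every $G\in L^{3/2}$.

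*Step 1.* Let $(g_k^1),\dots,(g_k^N)$ be pairwise independent frames with profiles $F^1,\dots,F^N$, and set
$$
G_k^N:=\sum_{j=1}^N\big((g_k^j)^{-1}\big)^*F^j\in\mathcal Z .
$$
We claim that
$$
\lim_k\|G_k^N\|_{3/2}^{3/2}=\sum_{j=1}^N\|F^j\|_{3/2}^{3/2}\le\Lambda/\gamma . \tag{7.1}
$$

Order each pair $i\ne j$ so that $\lambda_k^i/\lambda_k^j$ has a finite limit. By independence, $(g_k^j)^{-1}g_k^i$ converges locally uniformly either to infinity or to a constant. In the second case we put this constant into a finite set $Z_j$. Now let $U_j$ be any open sets with compact closure in $\mathbb R^3\setminus Z_j$. By construction, the sets $g_k^j(U_j)$ are pairwise disjoint for large $k$.

Since $\mathbf 1_{U_j}F^j$ can be made arbitrarily close to $F^j$ in $L^{3/2}$, this gives the equality in (7.1). By Lemma 7.2, applied to $u_k\circ g_k^j$, and by the scale invariance of the energy,
$$
\gamma\sum_j\int_{U_j}|F^j|^{3/2}\le\liminf_kt_k^{-3}\sum_j\int_{g_k^j(U_j)}|\nabla u_k|^3\le\Lambda .
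$$
Letting $U_j$ increase to $\mathbb R^3\setminus Z_j$ proves the inequality in (7.1).

*Step 2.* We construct the frames inductively, starting from $G_k^0=0$. Suppose that $N$ of them have been found. Let $R_k=F_k-G_k^N$ and $\rho_N=\lim_k\|R_k\|_*$. If $\rho_N=0$, the proof is complete, so assume that $\rho_N>0$.

By (7.1), $\limsup_k\|R_k\|_{3/2}\lesssim\Lambda^{2/3}$, uniformly in $N$. By (2.5) there are $s_k>0$ and $a_k\in\mathbb R^3$ such that, for large $k$,
$$
s_k\,|e^{s_k\Delta}R_k(a_k)|\gtrsim\Lambda^{-2/3}\rho_N^2 .
$$
As in [FL, Section 6], we put $g_k^{N+1}(x)=\sqrt{s_k}\,x+a_k$. The left side is then the length of the integral of $(g_k^{N+1})^*R_k$ against a fixed Gaussian. Hence
$$
(g_k^{N+1})^*R_k\rightharpoonup F^{N+1}\qquad\text{with}\qquad\|F^{N+1}\|_{3/2}\gtrsim\Lambda^{-2/3}\rho_N^2 . \tag{7.2}
$$
On the other hand, $(g_k^j)^*R_k\rightharpoonup0$ for $j\le N$. The new frame is therefore independent of the previous ones. It follows that $(g_k^{N+1})^*G_k^N\rightharpoonup0$, so $F^{N+1}$ is its profile.

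If the construction does not stop, then (7.1) and (7.2) give $\sum_N\rho_N^3<\infty$, so $\rho_N\to0$. A diagonal sequence of the forms $G_k^N$ has the required properties. ∎

## 8. Proof of Theorem 1.2

*The upper bound.* Let $\psi_0$ be a competitor in (1.2) of degree $d_0\ge1$, and let $\gamma_0$ be its quotient. As $M\to\infty$, the sphere $\mathbb S^2$ contains $M$ disjoint images of a square of side $(1-o(1))\sqrt{4\pi/M}$ under orientation-preserving $(1+o(1))$-bi-Lipschitz maps. To see this, divide the sphere into small geodesic triangles and use a much finer square grid in normal coordinates on each of them.

We place a copy of $\psi_0$ on each of these sets and extend by its boundary value. The resulting map $\psi:\mathbb S^2\to\mathbb S^2$ has degree $d=Md_0$, and
$$
\int_{\mathbb S^2}|d\psi|^3=(1+o(1))\,M\sqrt{M/4\pi}\ \gamma_0(4\pi d_0)^{3/2}=(1+o(1))\,4\pi\gamma_0\,d^{3/2}.
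$$
The map $\psi\circ h$ has Hopf invariant $d^2$, and $E(\psi\circ h)=4\pi\int_{\mathbb S^2}|d\psi|^3$. Given a large $Q$, take $M=\lfloor\sqrt Q/d_0\rfloor$. Then $0\le Q-d^2=O(Q^{1/2})$, and (2.4) gives
$$
E_Q\le E_{d^2}+(Q-d^2)E_1\le(16\pi^2\gamma_0+o(1))\,Q^{3/4}.
$$
Letting $\gamma_0\to\gamma$, we obtain $\limsup_{Q\to\infty}E_Q/Q^{3/4}\le16\pi^2\gamma$.

*The lower bound.* Let $Q_k=Q(u_k)\to\infty$ and $Q_k^{-3/4}E(u_k)\to\Lambda<\infty$. By (1.1), $\Lambda>0$, and by density we may assume that the $u_k$ are smooth. We apply Proposition 7.1 with $t_k=Q_k^{1/4}$. Then $\mathcal H(F_k)=16\pi^2$, so $\mathcal H(G_k)\to16\pi^2$ by (2.1). By (1.4),
$$
16\pi^2\le\liminf_k\|G_k\|_{3/2}^{3/2}\le\limsup_k\|G_k\|_{3/2}^{3/2}\le\Lambda/\gamma . \tag{8.1}
$$
This proves the asymptotic formula.

*The gap.* By (1.1) and Lemma 5.1, $E_Q>E(h)Q^{3/4}$ for each $Q\ge2$. By Lemma 6.1, the limit $16\pi^2\gamma$ also exceeds $E(h)=2\sqrt2\cdot16\pi^2$. Hence so does the infimum of $E_Q/|Q|^{3/4}$ over $|Q|\ge2$.

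*The shape of almost minimizers.* Pass to a subsequence along which the upper limit in (1.3) is a limit, and argue as for the lower bound. Now $\Lambda\le(1+\delta)16\pi^2\gamma$, so (8.1) and $\mathcal H(G_k)\to16\pi^2$ give $\limsup_k\mathcal D(G_k)\lesssim\delta$. By Theorem 1.3 there are $c_k\ge0$ and Möbius transformations $\Phi_k$ with
$$
\limsup_k\|G_k-c_k(h\circ\Phi_k)^*\omega\|_{3/2}^2\lesssim\delta .
$$
Since $\|h^*\omega\|_{3/2}^{3/2}=16\pi^2$, this bound and (8.1) imply that $\limsup_k|c_k-1|^2\lesssim\delta$. We may therefore replace $c_k$ by $1$. The first inequality in (2.1) and $\|F_k-G_k\|_*\to0$ now give (1.3). ∎

## References

[Bä] C. Bär, *The curl operator on odd-dimensional manifolds*, J. Math. Phys. 60 (2019).

[BMS] A. Bernand-Mantel, C. B. Muratov, T. M. Simon, *A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree ±1 harmonic maps from $\mathbb R^2$ to $\mathbb S^2$*, Arch. Ration. Mech. Anal. 239 (2021).

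[BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[BL] H. Brezis, E. H. Lieb, *Sobolev inequalities with remainder terms*, J. Funct. Anal. 62 (1985).

[FZ] A. Figalli, Y. R.-Y. Zhang, *Sharp gradient stability for the Sobolev inequality*, Duke Math. J. 171 (2022).

[FL] R. L. Frank, M. Loss, *Existence of optimizers in a Sobolev inequality for vector fields*, Ars Inven. Anal. (2022), Paper No. 1.

[Ge] P. Gérard, *Description du défaut de compacité de l'injection de Sobolev*, ESAIM Control Optim. Calc. Var. 3 (1998).

[GLZ] A. Guerra, X. Lamy, K. Zemas, *Sharp quantitative stability of the Möbius group among sphere-valued maps in arbitrary dimension*, Trans. Amer. Math. Soc. 378 (2025).

[HL] R. Hardt, F.-H. Lin, *Mappings minimizing the $L^p$ norm of the gradient*, Comm. Pure Appl. Math. 40 (1987).

[He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

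[ISS] T. Iwaniec, C. Scott, B. Stroffolini, *Nonlinear Hodge theory on manifolds with boundary*, Ann. Mat. Pura Appl. 177 (1999).

[LY] F. Lin, Y. Yang, *Existence of energy minimizers as stable knotted solitons in the Faddeev model*, Comm. Math. Phys. 249 (2004).

[Li] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, part 1*, Rev. Mat. Iberoamericana 1 (1985).

[Ni] D. A. Nicole, *Solitons with non-vanishing Hopf index*, J. Phys. G 4 (1978).

[Ri] T. Rivière, *Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$*, Comm. Anal. Geom. 6 (1998).

[SU] R. Schoen, K. Uhlenbeck, *Boundary regularity and the Dirichlet problem for harmonic maps*, J. Differential Geom. 18 (1983).

[So] S. Solimini, *A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 12 (1995).

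[Ur] H. Urakawa, *Stability of harmonic maps and eigenvalues of the Laplacian*, Trans. Amer. Math. Soc. 301 (1987).

[VK] A. F. Vakulenko, L. V. Kapitanskii, *Stability of solitons in $S^2$ in the nonlinear $\sigma$-model*, Soviet Phys. Dokl. 24 (1979).

[WZ1] G. Wang, M. Zhang, *On the sharp constants in curl-Sobolev inequalities on $\mathbb S^n$*, arXiv:2607.19091.

[WZ2] G. Wang, M. Zhang, *The sharp curl-Sobolev inequality*, arXiv:2607.23827.

[Zh] M. Zhang, *The sharp Chern–Simons–Sobolev inequality and its variants*, arXiv:2610.29769.
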